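\documentclass[12pt]{amsart}
\usepackage{amsmath, amsthm, amssymb}
\usepackage[margin=1.1in]{geometry}

\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\ii}{\mathrm i}
\newcommand{\cB}{\mathcal B}
\newcommand{\cR}{\mathcal R}
\newcommand{\cN}{\mathcal N}
\newcommand{\cD}{\mathcal D}
\DeclareMathOperator*{\osc}{osc}
\DeclareMathOperator{\RE}{Re}
\DeclareMathOperator{\IM}{Im}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem*{definition}{Definition}
\newtheorem{remark}[thm]{Remark}
\numberwithin{equation}{section}

\begin{document}

\title[Uniqueness for the Vortex-Wave System]{The Vortex-Wave System and Uniqueness for Nonconstant Vorticity}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The vortex-wave system describes point vortices moving through a planar ideal fluid of bounded vorticity. Solutions have been known to exist since 1991, but the uniqueness theory has required the vorticity to be constant near each vortex, even for smooth data. We prove uniqueness for H\"older continuous initial vorticity and, more generally, whenever its oscillation at distance $r$ from each vortex is $O(1/|\log r|)$. The proof is a weighted $L^\infty$ estimate in which the rapid rotation about a vortex makes up for the singularity of the weight. The case of vorticity that is merely bounded near a vortex remains open.
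\end{abstract}

\maketitle

\section{Introduction and Statement of the Main Theorem}

Let $K(x)=x^\perp/(2\pi|x|^2)$. Point vortices $z_1,\dots,z_m$ of strengths $\gamma_1,\dots,\gamma_m\neq0$, immersed in a planar ideal fluid of vorticity $\omega$, obey the vortex-wave system,
\begin{align*}
(VW)\quad\left\{
\begin{array}{l}
\partial_t\omega+\big(v+\sum_l\gamma_lK(\cdot-z_l)\big)\cdot\nabla\omega=0,\qquad v=K*\omega,\\[2pt]
\dot z_k=v(t,z_k)+\sum_{l\ne k}\gamma_lK(z_k-z_l),\\[2pt]
\omega|_{t=0}=\omega^0,\qquad z_k(0)=z_k^0.
\end{array}\right.
\end{align*}
With no vortices this is the Euler equation, for which Yudovich \cite{Yud} proved existence and uniqueness for bounded vorticity. Marchioro and Pulvirenti \cite{MP91} introduced $(VW)$ and constructed solutions for $\omega^0\in L^1\cap L^\infty$. These are global in time when the $\gamma_l$ have the same sign. Existence was later extended to vorticity in $L^p$, $p>2$ \cite{LMN}.

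Uniqueness was left open in \cite{MP91}. It was proved for vorticity that is initially constant near the vortices, by Starovoitov \cite{Star} under an additional Lipschitz assumption and by Lacave and Miot \cite{LM} for bounded, compactly supported vorticity. Later work on the viscous approximation \cite{NN} and on long-time behavior \cite{IJ} keeps the vorticity away from the vortices. We know of no uniqueness theorem that allows, for example, a smooth $\omega^0$ with $\nabla\omega^0(z_1^0)\ne0$.

It helps to see first why constancy matters. Take one vortex, of strength $\gamma$, identify $\R^2$ with $\C$, and let $X$ be the position of a fluid particle relative to the vortex. Then
\[
\dot X=\ii pX+u(t,X),\qquad p=\frac{\gamma}{2\pi|X|^2},
\]
where $u$ is log-Lipschitz. If the particle positions in two solutions differ by at most $D<1/2$, then
\begin{equation}\label{naive}
\frac{d}{dt}|X-\widetilde X|\le|p-\widetilde p|\,|\widetilde X|+CD|\log D|.
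\end{equation}
For a particle at distance $r$ from the vortex, the first term on the right is of size $r^{-2}\big||X|-|\widetilde X|\big|$. When the vorticity is constant near the vortex, particles with small $r$ can be rearranged without changing the velocity. They can then be left out of $D$, and Osgood's lemma applies. In general they cannot be left out, and the coefficient $r^{-2}$ is unbounded. Smoothness of $\omega^0$ is no obvious help, since the differential rotation winds the vorticity into arbitrarily fine spirals at once.

We take our approach from the work of Cozzi and Kelliher \cite{CK} on Euler solutions without spatial decay, which builds on Vishik's uniqueness proof \cite{Vishik}. They measure the difference of two solutions in an $L^\infty$ norm weighted by a power of the distance to a point. They split the nonlocal terms into dyadic pieces, across each of which the weight can be moved. They also leave free the number $N$ of dyadic scales retained, paying a factor $N$ in the growth rate and an exponentially small error for the other scales. We do the same, with the weight centered at a vortex. In view of \eqref{naive}, the weight must be
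\[
g(x)=|x-z_k^0|^{-2},
\]
and it must act on the difference of the distances to the vortex.

\begin{definition}
Let $\omega^0\in L^1\cap L^\infty(\R^2)$ and let $z_1^0,\dots,z_m^0$ be distinct. A \emph{Lagrangian solution} of $(VW)$ on $[0,T]$ is a jointly measurable family of measure-preserving bijections $\phi_t$ of $\R^2$, with $\phi_0$ the identity, such that for every $x$ the path $\phi_t(x)$ is $C^1$ and
\[
\frac d{dt}\phi_t(x)=v(t,\phi_t(x))+\sum_{l:\,z_l^0\ne x}\gamma_lK(\phi_t(x)-z_l(t)).
\]
Here $z_l(t)=\phi_t(z^0_l)$, $\omega(t)=\omega^0\circ\phi_t^{-1}$, and $v=K*\omega$.
\end{definition}

In particular, the vortices do not collide on $[0,T]$. Below, $\osc$ denotes the (essential) supremum minus the (essential) infimum.

\begin{thm}\label{main}
Let $\omega^0\in L^1\cap L^\infty(\R^2)$. Assume that for some $A>0$, every $k$, and every $0<r\le1/2$,
\begin{equation}\label{hyp}
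\osc_{r\le|x-z_k^0|\le2r}\omega^0\le\frac{A}{\log(1/r)}.
\end{equation}
Then for every $T>0$, $(VW)$ has at most one Lagrangian solution on $[0,T]$. For this solution there is a constant $C$ such that, whenever $r=|x-z_k^0|>0$ is sufficiently small,
\begin{equation}\label{adiabatic}
\sup_{0\le t\le T}\big||\phi_t(x)-z_k(t)|-r\big|\le Cr^3\log^2(1/r).
\end{equation}
\end{thm}

\begin{remark}
Together with the existence theorem of \cite{MP91}, Theorem \ref{main} gives a unique global solution when the $\gamma_l$ have the same sign. For one vortex and compactly supported vorticity, it is shown in \cite{LM} that distributional solutions with $\omega\in L^\infty(0,T;L^1\cap L^\infty)$ are Lagrangian. In that setting uniqueness therefore holds among distributional solutions.
\end{remark}

Condition \eqref{hyp} holds for every H\"older continuous $\omega^0\in L^1\cap L^\infty$, wherever the vortices are placed. It also holds if
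\[
|\omega^0(x)-c_k|\le C/\big|\log|x-z_k^0|\big|
\]
near each $z_k^0$, for some constants $c_k$, with no regularity at any other point. It even admits some vorticities with no limit at a vortex, such as one equal to $\sin\log\big|\log|x-z_k^0|\big|$ nearby.

The main difficulty is that the time derivative of the weighted difference is too large by a factor $r^{-2}$. We recover this factor by integrating in time. The radial velocity that one particle induces at another is an angular derivative, so it averages out as the first particle overtakes the second. Particles at very different radii overtake each other rapidly, and one integration by parts suffices. For particles at comparable radii, we need to know that their relative angular velocity changes little during an encounter. This is itself an estimate of the kind we are trying to prove, and we obtain it by a bootstrap in Lemma \ref{straight}.

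The integration by parts is the classical method of averaging. The separation of slow and fast encounters recalls the arguments of Pfaffelmoser \cite{Pf} and Schaeffer \cite{Sch} for the Vlasov-Poisson system. Giving positions and velocities different weights, depending on the size of the error, is an idea used for that system by Iacobelli \cite{Iac}. Comparing flow maps to prove uniqueness follows \cite{MP94}.

Theorem \ref{main} does not settle uniqueness for arbitrary $\omega^0\in L^1\cap L^\infty$. For instance, it does not cover a vortex placed on the edge of a vortex patch. Condition \eqref{hyp} is used only to cancel one logarithm, in \eqref{count}, and we do not know whether it can be removed.

\section{Definitions and Preliminary Lemmas}

Fix two Lagrangian solutions, $\phi$ and $\widetilde\phi$, on $[0,T]$, with the same initial data. Statements made for one hold for both. Let $d\in(0,1]$ be a lower bound for the distance between distinct vortices in either solution. Constants $C,c>0$ depend only on $T$, $d$, $A$, and the data, and $x\approx y$ means $cy\le x\le Cy$. Set
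\[
L(r)=\log(e+1/r).
\]
Then $rL(r)$ is increasing, and $L(r\ell)\le L(r)+\log(1/\ell)$ for $0<\ell\le1$. We will also use the identity
\begin{equation}\label{Kdiff}
|K(b)-K(b')|=\frac{|b-b'|}{2\pi|b||b'|}.
\end{equation}

\begin{lem}\label{classical}
The field $v$ is bounded, and $|v(t,x)-v(t,y)|\le C|x-y|L(|x-y|)$. If $\sup|\phi_t-\widetilde\phi_t|\le D$, then $\|v(t)-\widetilde v(t)\|_{L^\infty}\le CDL(D)$.
\end{lem}

\begin{proof}
The first two claims are classical \cite{MP94}. For the last, write
\[
(v-\widetilde v)(t,x)=\int(K(b)-K(b'))\,\omega^0(y)\,dy,\qquad b=x-\phi_t(y),\quad b'=x-\widetilde\phi_t(y).
\]
Where $|b|\le2D$ we have $|b'|\le3D$, and each term contributes at most $CD$ because the flows preserve measure. Elsewhere $|K(b)-K(b')|\le CD|b|^{-2}$, which contributes at most $CDL(D)$.
\end{proof}

For the rest of this section we fix a vortex $z=z_k$, of strength $\gamma=\gamma_k$. A \emph{label} is a point $a\in\C\setminus\{0\}$, and it stands for the particle or vortex starting at $z^0+a$. Define
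\[
X(t,a)=\phi_t(z^0+a)-z(t),\qquad
\nu=\omega^0(z^0+a)\,da+\sum_{l\ne k}\gamma_l\delta_{z_l^0-z^0},
\]
and
\[
w=\log X,\qquad I=|X|^2,\qquad p=\frac{\gamma}{2\pi I},\qquad U=\dot w-\ii p.
\]
Here $w$ lies on the cylinder $\C/2\pi\ii\Z$. For $s$ on the cylinder, $|s|$ is its distance to $0$, and $\partial_\theta$ is the derivative in the direction $\ii$. A prime means evaluation at the label $a'$, which will be the variable of integration for $\nu$.

Since $K(x)=\ii/(2\pi\bar x)$, a fluid particle has $U=u(t,X)/X$, where
\[
u(t,y)=v(t,z+y)+\sum_{l\ne k}\gamma_lK(z+y-z_l)-\dot z.
\]
The same holds for another vortex, with its own term omitted. The field $u$ vanishes at $y=0$ and is log-Lipschitz on $|y|\le d/2$. Hence, if $|X|,|X'|\le d/2$ and $0<\ell\le1$,
\begin{equation}\label{U}
|U|\le CL(|X|),\qquad\text{and}\qquad
|U-U'|\le C\ell L(|X|\ell)\quad\text{when }|w-w'|\le6\ell.
\end{equation}
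If $|X|\ge d/2$, then $|U|\le C+C\sum_{l\ne k}|X+z-z_l|^{-1}$, again with the own term omitted for a vortex.

We next compute the radial motion of a fluid particle. We have
\[
\bar X\,u(t,X)=\frac{\ii}{2\pi}\int\bar X\Big(\frac1{\bar X-\bar X'}+\frac1{\bar X'}\Big)d\nu
=\frac{\ii}{2\pi}\int\overline{\Big(\frac{e^{2s}}{e^s-1}\Big)}\,d\nu,\qquad s=w-w'.
\]
The function $e^{2s}/(e^s-1)$ is the derivative of $\log(e^s-1)+e^s$. Since $\dot I=2\RE(\bar Xu)$, it follows that
\begin{equation}\label{Idot}
\pi\dot I=-\int\partial_\theta h(w-w')\,d\nu,\qquad h(s)=\log|e^s-1|+\RE e^s.
\end{equation}

Let $\Phi\in C_c^\infty([0,1))$ equal $1$ near $0$, and for $j\ge1$ set
\[
h_j(s)=-\int_{2^{-j}}^{2^{1-j}}\Phi(|s|/\ell)\,\frac{d\ell}{\ell}.
\]
Near $s=0$, the sum $\sum_{j\ge1}h_j$ equals $\log|s|$ plus a constant, so $h-\sum_{j\ge1}h_j$ is smooth. Using a cutoff in $\RE s$, write this difference as $h_0+h_\infty$, with $h_0$ supported in $|\RE s|\le2$ and $h_\infty$ in $|\RE s|\ge1$. For $j\ge0$, the function $h_j$ is supported in $|s|\le4\cdot2^{-j}$. For $0\le n\le2$ we have
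\[
|\nabla^nh_j|\le C2^{jn},\qquad|\nabla^nh_\infty(s)|\le C\min\{e^{2\RE s},e^{\RE s}\}.
\]

On the support of $h_\infty(w-w')$ we have $|p-p'|\approx\max\{|p|,|p'|\}$. Therefore
\[
F(w,w')=\frac{h_\infty(w-w')}{p-p'}
\]
is a smooth function of $(w,w')$, and for $0\le n\le2$,
\begin{equation}\label{F}
|\nabla^nF|\le C\beta(|X|,|X'|),\qquad\beta(r,r'):=\min\{r^4/r'^2,\;rr'\}.
\end{equation}
Changing variables from $a'$ to $X'$ and using $\omega(t)\in L^1\cap L^\infty$, we find that for $0<r\le1$,
\begin{equation}\label{beta}
\begin{split}
&\int\beta(r,|X'|)\Big(1+\frac r{|X'|}\Big)\,d|\nu|\le Cr^4L(r),\\
&\int\beta(r,|X'|)\Big(1+\frac r{|X'|}\Big)|U'|\,d|\nu|\le Cr^4L(r)^2.
\end{split}
\end{equation}
The singularities of $U'$ at the other vortices are integrable, and they lie where $\beta\le Cr^4$.

Along trajectories,
\[
\frac d{dt}F(w,w')=\partial_\theta h_\infty(w-w')+\nabla_wF\cdot U+\nabla_{w'}F\cdot U'.
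\]
On any time interval where $|X|\le e^{-5}d$, Fubini's theorem thus turns \eqref{Idot} into
\begin{equation}\label{normal}
\frac d{dt}(\pi I+\cB)=\cR-\cN,
\end{equation}
where
\begin{gather*}
\cB=\int F\,d\nu,\qquad\cR=\int(\nabla_wF\cdot U+\nabla_{w'}F\cdot U')\,d\nu,\\
\cN=\sum_{j\ge0}\cN_j,\qquad\cN_j=\int\partial_\theta h_j(w-w')\,d\nu.
\end{gather*}
The other vortices do not contribute to $\cN$. So $|\cN_j|\le C2^{-j}|X|^2$, and with $r=|X|$,
\begin{equation}\label{BRN}
|\cB|\le Cr^4L(r),\qquad|\cR|\le Cr^4L(r)^2,\qquad|\cN|\le Cr^2.
\end{equation}

\begin{lem}\label{radii}
There is $\Gamma\ge1$ such that $\Gamma^{-1}|a|\le|X(t,a)|\le\Gamma|a|$ for all labels $a$ and all $t\in[0,T]$.
\end{lem}

\begin{proof}
Choose $r_1\le e^{-5}d$ so small that $|\cB|\le I$ when $|X|\le r_1$. If $|X|\le r_1$ throughout $[0,T]$, then $\pi I+\cB\approx I$, and the claim follows from \eqref{normal}, \eqref{BRN}, and Gronwall's lemma.

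Otherwise $|X|>r_1$ at some time. By \eqref{U}, $|\frac d{dt}\log|X||\le CL(|X|)$ whenever $|X|\le d/2$, so $|X|\ge c$ on $[0,T]$. Outside a fixed ball containing the vortices we have $|\dot X|\le C$. Hence $\sup_t|X|\le\inf_t|X|+C\le C\inf_t|X|$.
\end{proof}

We take $\Gamma$ and $r_1$ to be the same for all vortices and both solutions. Set $\Lambda=e^7\Gamma^2$, fix $r_0>0$ with $e\Gamma\Lambda r_0\le r_1$, and for $0<r\le r_0$ let
\[
\Omega_r=\{a':r/\Lambda\le|a'|\le\Lambda r\}.
\]
If $|a|=r$ and $|w-w'|\le7$ at some time, then $a'\in\Omega_r$.

By \eqref{hyp}, applied on a bounded number of overlapping annuli, there is a constant $c_r$ such that $\zeta_r(a'):=\omega^0(z^0+a')-c_r$ satisfies $|\zeta_r|\le C/L(r)$ a.e.\ on $\Omega_r$. The flow preserves measure, and $\partial_\theta h_j$ has mean zero on every circle. Hence, for $|a|=r$,
\begin{equation}\label{Nj}
\cN_j=\int_{\Omega_r}\partial_\theta h_j(w-w')\,\zeta_r(a')\,da'.
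\end{equation}
The same formula holds at any other label while it stays within distance $1$ of $a$ on the cylinder.

Let $a\in\Omega_r$, $0<\ell\le1$, and $\mu\ge1$. At each time, $da'=|X'|^2\,d(\RE w')\,d(\IM w')$, and $|p-p'|\ge cr^{-2}|\RE(w-w')|$ for $a'\in\Omega_r$. Therefore,
\begin{equation}\label{count}
\int_{\Omega_r\cap\{|w-w'|\le6\ell\}}\frac{|\zeta_r(a')|\,da'}{|p-p'|+\mu\ell}
\le\frac{Cr^2\ell}{L(r)}\int_0^{6\ell}\frac{db}{r^{-2}b+\mu\ell}\le Cr^4\ell.
\end{equation}

The next lemma describes the averaging for one pair of particles at one scale. It needs no bound on the derivative of their relative angular velocity $q$.

\begin{lem}\label{average}
Let $0<\ell\le1$ and $\mu>0$. Let $f$ be a $C^1$ function on the cylinder, supported in $|s|\le4\ell$, with $|f|\le1$ and $|\nabla f|\le1/\ell$. On a compact interval $J$, let $s(t)$ be a $C^1$ curve in the cylinder, $q$ a continuous real function, and $\psi$ a $C^1$ function. Assume that on every subinterval where $|s(t)|<5\ell$,
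\[
\osc q\le\mu\ell,\qquad|\dot s-\ii q|\le\mu\ell.
\]
Then, with $E(t)=\mathbf 1_{\{|s(t)|<5\ell\}}/(|q(t)|+\mu\ell)$,
\[
\Big|\int_J\partial_\theta f(s)\,\psi\,dt\Big|\le C\sum_{t\in\partial J}|\psi(t)|E(t)+C\int_J(\mu|\psi|+|\dot\psi|)E\,dt.
\]
\end{lem}

\begin{proof}
On a component of $\{t\in J:|s(t)|<5\ell\}$, let $q_*$ be any value taken by $q$, and put $\kappa=q_*/(q_*^2+\mu^2\ell^2)$. There we have $|q_*|+\mu\ell\approx|q|+\mu\ell$, so $|\kappa|\le CE$. Also,
\[
\frac d{dt}f(s)=q_*\partial_\theta f(s)+O(\mu).
\]
Consequently,
\[
\partial_\theta f(s)=\kappa\frac d{dt}f(s)+O(\mu|\kappa|)+\frac{\mu^2\ell^2}{q_*^2+\mu^2\ell^2}\,\partial_\theta f(s)
=\kappa\frac d{dt}f(s)+O(\mu E).
\]
Multiply by $\psi$, integrate by parts, and sum over the components. The boundary terms vanish except on $\partial J$, because $f=0$ where $|s|=5\ell$.
\end{proof}

To apply Lemma \ref{average} we must control oscillations of $p-p'$. Let $\Theta\ge1$ be a parameter. \emph{Until $\Theta$ is fixed in Lemma \ref{straight}, all constants are independent of it.} For $0<\varrho\le r_0$, let $M(\varrho)$ be the least $M\ge1$ for which the following hold in both solutions, for all labels with $\varrho\le|a|\le\Lambda r_0$ and all intervals $J\subset[0,T]$:
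\begin{enumerate}
\item[(i)] If $\Theta L(|a|)|J|\le1$, then $\osc_Jp\le ML(|a|)$.
\item[(ii)] If $0<\ell\le1$, $\Theta L(|a|\ell)|J|\le1$, and $a'$ is a label with $|w-w'|\le\ell$ on $J$, then $\osc_J(p-p')\le M\ell L(|a|\ell)$.
\end{enumerate}
Since $\dot p=-2p\RE U$, \eqref{U} shows that (i) and (ii) hold at the label $a$ with $M=C|a|^{-2}$. Thus,
\begin{equation}\label{crude}
M(\varrho)\le C\varrho^{-2}.
\end{equation}

\begin{lem}\label{near}
Let $|a|=r\le r_0$, let $M=M(r/\Lambda)$, and let $J\subset[0,T]$ be a compact interval of positive length.

\textup{(a)} If $\Theta L(r)|J|\le1$, then
\[
\Big|\int_J\cN\,dt\Big|\le Cr^4(1+M/\Theta).
\]

\textup{(b)} Let $\widehat\cN$ and $\widehat s$ denote the quantities $\cN$ and $s=w-w'$, either for the other solution at the label $a$, or for the same solution at a label $b$ with $|w(a)-w(b)|\le1$ on $J$. Let $0<\delta\le1$, $\mu\ge1/|J|$, and $\Theta L(r\delta)|J|\le1$. Assume that for all $a'\in\Omega_r$,
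\[
|s-\widehat s\,|\le\delta,\qquad\Big|\frac d{dt}(s-\widehat s\,)\Big|\le\mu\delta\qquad\text{on }J.
\]
Then
\[
\Big|\int_J(\cN-\widehat\cN)\,dt\Big|\le Cr^4\delta L(r\delta)\,(\mu|J|+M/\Theta).
\]
\end{lem}

\begin{proof}
For (a), take $\delta=1$ and $\mu=1/|J|$ in what follows. Put $Q=\mu|J|+M/\Theta\ge1$. For $\ell=2^{-j}$, $j\ge0$, put
\[
n_\ell=L(r\ell),\qquad\mu_\ell=C'\big(\mu+n_\ell+Mn_\ell(1+\Theta n_\ell|J|)\big),
\]
with $C'$ a large constant. Since $n_\ell\le L(r\delta)(1+\log_+(\delta/\ell))$,
\begin{equation}\label{mul}
1\le\mu_\ell|J|\le CQ\,(1+\log_+(\delta/\ell))^2.
\end{equation}

Let $a'\in\Omega_r$ and $q=p-p'$. On any subinterval of $J$ where $|s|\le6\ell$, we claim that
\begin{equation}\label{hypavg}
\osc q\le\mu_\ell\ell,\qquad|\dot s-\ii q|+\mu\ell\le\mu_\ell\ell.
\end{equation}
For the first bound, divide the subinterval into at most $C(1+\Theta n_\ell|J|)$ pieces. On each piece use (ii) if $6\ell\le1$, and use (i) for both labels if $6\ell>1$. The second bound follows from \eqref{U}, because $\dot s-\ii q=U-U'$. The same bounds hold for the hatted quantities.

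We begin with the scales $\ell\le\delta$. Apply Lemma \ref{average} with $f=ch_j$, $\psi=1$, and $\mu_\ell$ in place of $\mu$, and integrate against $|\zeta_r|\,da'$. By \eqref{Nj} and \eqref{count},
\[
\Big|\int_J\cN_j\,dt\Big|\le Cr^4\ell\,(1+\mu_\ell|J|).
\]
By \eqref{mul}, the sum over $\ell\le\delta$ is at most $Cr^4\delta Q$. This proves (a). The same bound for $\widehat\cN_j$ disposes of these scales in (b).

Now let $\ell>\delta$. As $\delta<\pi$, the difference $\widehat s-s$ has a $C^1$ lift $\psi\colon J\to\C$ with $|\psi|\le\delta$ and $|\dot\psi|\le\mu\delta$. With $s_\sigma=s+\sigma\psi$,
\[
\partial_\theta h_j(\widehat s\,)-\partial_\theta h_j(s)=\int_0^1\partial_\theta(\nabla h_j)(s_\sigma)\cdot\psi\,d\sigma.
\]
Where $|s_\sigma|<5\ell$ we have $|s|\le6\ell$, and then $|\dot s_\sigma-\ii q|\le\mu_\ell\ell$ by \eqref{hypavg}. So Lemma \ref{average} applies to the curve $s_\sigma$, with the same $q$, and with $f$ a component of $c\ell\nabla h_j$. Using \eqref{count} and \eqref{mul} again gives
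\[
\Big|\int_J(\cN_j-\widehat\cN_j)\,dt\Big|\le C\,\frac\delta\ell\,r^4\ell\,(1+\mu_\ell|J|)\le Cr^4\delta Q.
\]
There are at most $CL(r\delta)$ such scales, and (b) follows.
\end{proof}

\begin{lem}\label{straight}
The parameter $\Theta$ can be chosen so that $\sup_{0<\varrho\le r_0}M(\varrho)<\infty$.
\end{lem}

\begin{proof}
Put $M'=M(\varrho/\Lambda)$. We show that
\begin{equation}\label{recursion}
M(\varrho)\le C_1+C_1M'/\Theta.
\end{equation}
For $r_0<|a|\le\Lambda r_0$, the bound $C|a|^{-2}$ is already sufficient. So let $\varrho\le r=|a|\le r_0$.

For (i), integrate \eqref{normal} over subintervals of $J$. By \eqref{BRN} and Lemma \ref{near}(a),
\[
\osc_JI\le Cr^4L(r)(1+M'/\Theta).
\]
Since $I\approx r^2$, this gives $\osc_Jp\le CL(r)(1+M'/\Theta)$.

For (ii), call the second label $b$, and mark quantities at $b$ with a hat. Let $|w-\widehat w|\le\delta\le1$ on $J$, let $n=L(r\delta)$, and assume $\Theta n|J|\le1$. By the mean value theorem, $|\IM\frac d{dt}(w-\widehat w)|\le2\delta/|J|$ at some time in $J$. At that time, \eqref{U} gives $|p-\widehat p\,|\le2\delta/|J|+C\delta n$. By the definition of $M'$ and \eqref{U}, on all of $J$ we then have
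\begin{equation}\label{relvel}
|p-\widehat p\,|+\Big|\frac d{dt}(w-\widehat w)\Big|\le C\delta\,(|J|^{-1}+M'n).
\end{equation}
Thus Lemma \ref{near}(b) applies on each subinterval $J'\subset J$, with $\mu=C(|J'|^{-1}+M'n)$. It yields
\[
\Big|\int_{J'}(\cN-\widehat\cN)\,dt\Big|\le Cr^4\delta n\,(1+M'/\Theta).
\]
By \eqref{U}, \eqref{F}, and \eqref{beta},
\[
|\cB-\widehat\cB|\le Cr^4L(r)\delta,\qquad|\cR-\widehat\cR|\le Cr^4L(r)\delta n.
\]
Hence \eqref{normal} gives $\osc_J(I-\widehat I\,)\le Cr^4\delta n(1+M'/\Theta)$.

Finally, $p-\widehat p=P\,(\widehat I-I)$ with $P=\gamma/(2\pi I\widehat I\,)$. Here $|P|\le Cr^{-4}$ and $|\dot P/P|\le CL(r)$. Using \eqref{relvel},
\[
\osc_J(p-\widehat p\,)\le Cr^{-4}\osc_J(I-\widehat I\,)+CL(r)|J|\sup_J|p-\widehat p\,|\le C\delta n\,(1+M'/\Theta).
\]
This proves \eqref{recursion}, and we may assume $C_1\ge1$.

Choose $\Theta=2C_1\Lambda^2$. Iterating \eqref{recursion} $j$ times and then using \eqref{crude} gives
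\[
M(\varrho)\le2C_1+(2\Lambda^2)^{-j}\,C\Lambda^{2j}\varrho^{-2}.
\]
Letting $j\to\infty$, we obtain $M(\varrho)\le2C_1$.
\end{proof}

From now on $\Theta$ has this value, and both $\Theta$ and $M$ are absorbed into the constants.

\section{Proof of Theorem \ref{main}}

Let $|a|=r\le r_0$, and divide $[0,T]$ into at most $CL(r)$ intervals to which (i) applies. Lemma \ref{straight} gives $|p(t)-p(0)|\le CL(r)^2$. By Lemma \ref{radii}, this implies \eqref{adiabatic}.

We turn to uniqueness. Suppose that $\phi_t=\widetilde\phi_t$ for $t\le t_0$, where $0\le t_0<T$. It suffices to extend the equality over a further time interval whose length does not depend on $t_0$.

Define
\[
S_1(t)=\sup_{x\in\R^2}|\phi_t(x)-\widetilde\phi_t(x)|,\qquad
S_2(t)=\max_k\sup_{0<|a|\le r_0}|a|^{-2}\,\big||X(t,a)|-|\widetilde X(t,a)|\big|,
\]
where $X$ and $\widetilde X$ are taken relative to the $k$-th vortex of the respective solution. The weighted quantity $S_2$ is bounded by \eqref{adiabatic}. The quantity $S_1$ is bounded because, by Lemma \ref{radii}, each particle either stays near a vortex or has bounded speed.

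Let $N$ be large, and let $\Xi\ge1$ be a constant to be chosen. Constants below are independent of $N$, $\Xi$, and $t_0$. Set
\[
\lambda=\Xi N,\qquad\tau=\frac1{\Xi^2N},\qquad
\cD(t)=\max\Big\{N^2e^{-N},\ \sup_{[0,t]}S_1,\ \lambda^{-1}\sup_{[0,t]}S_2\Big\}.
\]
Fix $J=[t_1,t_2]\subset[t_0,T]$ with $|J|\le\tau$, and write $D=\cD(t_2)$. Note that $L(D)\le CN$. Our goal is the inequality
\begin{equation}\label{goal}
D\le C\cD(t_1)+CD/\Xi.
\end{equation}

We first collect some pointwise bounds on $J$. Put
\[
e_l(x)=\min\{|x-z_l^0|^{-1},\,D|x-z_l^0|^{-2}\},\qquad e_l(z_l^0)=0.
\]
By Lemma \ref{classical}, Lemma \ref{radii}, and \eqref{Kdiff},
\begin{equation}\label{phidot}
\Big|\frac d{dt}(\phi_t-\widetilde\phi_t)\Big|\le CND+C\sum_le_l.
\end{equation}
The right-hand side is at most $CND$ for the vortices, and for particles that start at distance at least $r_0$ from every vortex.

In the frame of the $k$-th vortex, $XU=\frac d{dt}\phi_t-\gamma K(X)-\dot z$. The same argument therefore gives
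\begin{equation}\label{udiff}
|XU-\widetilde X\widetilde U|\le CND+C\sum_{l\ne k}e_l.
\end{equation}
Since $|X-\widetilde X|\le2D$ and $|X|\approx|\widetilde X|\approx|a|$, it follows that for every label,
\begin{equation}\label{wU}
|w-\widetilde w|\le\frac{CD}{|a|},\qquad
|U-\widetilde U|\le\frac C{|a|}\Big(ND+D|\widetilde U|+\sum_{l\ne k}e_l\Big).
\end{equation}
The weight in $S_2$ is designed to give
\begin{equation}\label{pdiff}
|p-\widetilde p\,|\le C\lambda D/|a|\qquad\text{for }0<|a|\le\Lambda r_0.
\end{equation}
(For $|a|>r_0$ this follows from $|X-\widetilde X|\le2D$.)

Now we estimate $S_1$. For $0<|a|\le r_0$,
\[
\frac d{dt}(X-\widetilde X)=\ii p(X-\widetilde X)+\ii(p-\widetilde p\,)\widetilde X+(XU-\widetilde X\widetilde U).
\]
The first term does not change $|X-\widetilde X|$. The other two are at most $C\lambda D$, by \eqref{pdiff} and \eqref{udiff}. Using \eqref{phidot} for the vortices and the remaining particles, we obtain
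\begin{equation}\label{S1}
\sup_JS_1\le3\cD(t_1)+C\lambda\tau D=3\cD(t_1)+CD/\Xi.
\end{equation}

To estimate $S_2$, fix a vortex and a label with $|a|=r\le r_0$. We treat the two ranges $r\le e^{-N}$ and $r>e^{-N}$ separately. In the first, \eqref{adiabatic} for the two solutions gives
\begin{equation}\label{core}
r^{-2}\big||X|-|\widetilde X|\big|\le CrL(r)^2\le CN^2e^{-N}\le C\cD(t_1).
\end{equation}

In the second range, $L(r)\le CN$. For $J'=[t_1,t]\subset J$, \eqref{normal} gives
\begin{equation}\label{split}
\pi\big[I-\widetilde I\,\big]_{t_1}^t=T_1+T_2+T_3,
\end{equation}
where
\[
T_1=-\big[\cB-\widetilde\cB\big]_{t_1}^t,\qquad
T_2=\int_{J'}(\cR-\widetilde\cR)\,dt,\qquad
T_3=-\int_{J'}(\cN-\widetilde\cN)\,dt.
\]

For $T_1$, note that along the shortest segment from $(w,w')$ to $(\widetilde w,\widetilde w')$ the two radii remain comparable to $r$ and $|a'|$. So \eqref{F}, \eqref{wU}, and \eqref{beta} give
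\[
|T_1|\le C\int\beta(r,|a'|)\Big(\frac Dr+\frac D{|a'|}\Big)d|\nu|\le Cr^3ND.
\]

For $T_2$, the same reasoning gives
\[
|\cR-\widetilde\cR|\le C\int\beta(r,|a'|)\Big[\Big(\frac Dr+\frac D{|a'|}\Big)(|\widetilde U|+|\widetilde U'|)+|U-\widetilde U|+|U'-\widetilde U'|\Big]d|\nu|.
\]
Insert \eqref{wU}. At distance at least $d/2$ from $z_l^0$ we have $e_l\le CD$. Within distance $d/2$ of $z_l^0$, $l\ne k$, we have $|a'|\ge d/2$ and $\beta\le Cr^4$, while
\[
\int e_l|\omega^0|\,dx\le CDL(D)\le CND.
\]
All other terms are controlled by \eqref{beta} and $|\widetilde U|\le CN$. Hence $|\cR-\widetilde\cR|\le Cr^3N^2D$. Since $\tau\le1/N$,
\[
|T_2|\le Cr^3ND.
\]

It remains to estimate $T_3$. Every label in $\Omega_r$, including $a$, has $|\widetilde U|\le CN$ and $e_l\le CD$ for $l\ne k$. By \eqref{wU} and \eqref{pdiff}, there is $C_2\ge1$ such that, with $\delta=C_2D/r$,
\[
|s-\widetilde s\,|\le\delta,\qquad\Big|\frac d{dt}(s-\widetilde s\,)\Big|\le C\lambda\delta\qquad\text{for all }a'\in\Omega_r.
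\]
Both $L(r)$ and $L(r\delta)$ are at most $CN$. If $\Xi$ is large enough, $J'$ therefore satisfies the length conditions of Lemma \ref{near}. When $\delta\le1$, we apply part (b) of that lemma with $\mu=|J'|^{-1}+C\lambda$, for which $\mu|J'|\le C$. When $\delta>1$, we apply part (a) to each solution. In both cases,
\[
|T_3|\le Cr^4\delta N\le Cr^3ND.
\]

We substitute these three bounds into \eqref{split} and use $|I-\widetilde I|\approx r\big||X|-|\widetilde X|\big|$. Together with \eqref{core}, this yields
\begin{equation}\label{S2}
\lambda^{-1}\sup_JS_2\le C\cD(t_1)+CND/\lambda=C\cD(t_1)+CD/\Xi.
\end{equation}
Inequalities \eqref{S1} and \eqref{S2} prove \eqref{goal}.

Now fix $\Xi$ so large that the last term in \eqref{goal} is at most $D/2$. Then $\cD(t_2)\le C_3\cD(t_1)$, with $C_3\ge2$ independent of $N$. Since $\cD(t_0)=N^2e^{-N}$, iteration over intervals of length $\tau$ gives
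\[
S_1(t)\le C_3N^2\exp\big(N\,[(t-t_0)\,\Xi^2\log C_3-1]\big),\qquad t_0\le t\le T.
\]
The left-hand side does not depend on $N$. Letting $N\to\infty$ shows that $S_1(t)=0$ whenever $t-t_0<1/(\Xi^2\log C_3)$. Starting from $t_0=0$, finitely many such steps give $\phi=\widetilde\phi$ on $[0,T]$. \qed

\end{document}
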